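\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\oF}{\overline{F}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[The rational curve compactification is toroidal]{The rational curve compactification of the moduli space of K3 surfaces is toroidal}
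\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Alexeev and Engel compactified the moduli space of polarized K3 surfaces by stable pairs, using the sum of the rational curves in the polarizing linear system, and proved that the normalization is semitoroidal. We give a criterion for a semitoroidal compactification to be toroidal (Theorem \ref{criterion}). We verify it by means of the curves of genus one that sweep out a K3 surface (Theorems \ref{integral}, \ref{three}). It follows that the normalization is toroidal in every degree (Theorem \ref{main}).
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. Varieties are irreducible, and neighbourhoods are Euclidean unless we say otherwise. A rational curve is an integral curve of geometric genus $0$. An ADE K3 surface is a projective surface with at most rational double points whose minimal resolution is a K3 surface.

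Let $F = F_{2d}$ be the $19$-dimensional moduli space of ADE K3 surfaces $X$ with a primitive ample line bundle $L$ of degree $2d$. It is an arithmetic quotient of a bounded symmetric domain. So it has the Baily--Borel compactification, the toroidal compactifications defined by fans (\cite{AMRT}), and between them the semitoroidal compactifications defined by semifans (\cite{Lo03}). The cones of a semifan, unlike those of a fan, may have infinitely many faces.

A \emph{stable K3 pair} $(X, \epsilon R)$ consists of a projective surface $X$ with $\omega_X \simeq \sO_X$ and $H^1(\sO_X) = 0$, and an effective ample Cartier divisor $R$, such that $(X, \epsilon R)$ is semi-log canonical for $0 < \epsilon \ll 1$. Suppose that a divisor $R \in |nL|$ is chosen algebraically on the general member of $F$. The closure $\oF^R$ of the resulting pairs in the moduli space of stable K3 pairs is a projective variety. The \emph{rational curve divisor} is the choice
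$$R^{\rm rc} := \sum_{G \in |L|,\ G\ {\rm rational}} G\,\, .$$
Alexeev and Engel call $R$ \emph{recognizable} if, roughly, its limit on a Kulikov surface does not depend on the smoothing. We use this notion only through their two main theorems (\cite[Thms. 1, 2]{AE23}): \emph{if $R$ is recognizable, then the normalization of $\oF^R$ is the semitoroidal compactification of $F$ defined by a semifan $\fF_R$; and $R^{\rm rc}$ is recognizable for every $d$.}

For principally polarized abelian varieties with their theta divisors, the same construction gives a toroidal compactification (\cite{Al02}). In this note we answer the following question, which \cite{AE23} leaves open. (The divisor $R^{\rm rc}$ also appears in the recent problem list \cite{JS26}.)

\begin{question}\label{question}
Is the normalization of $\oF^{R^{\rm rc}}$ toroidal? That is, is the semifan of the rational curve divisor a fan?
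\end{question}

The answer is affirmative in all degrees:

\begin{theorem}\label{main}
Let $d \ge 1$. Let $R = R^{\rm rc}$, or more generally let $R$ be a recognizable divisor whose support contains that of $R^{\rm rc}$ on the general member of $F_{2d}$. Let $\oF$ be the normalization of $\oF^R$. Then:

(1) Every irreducible component of $\oF \setminus F_{2d}$ is a divisor.

(2) The semifan $\fF_R$ is a fan. Thus $\oF$ is a toroidal compactification of $F_{2d}$.
\end{theorem}

Assertion (1) is implied by (2), but we prove it first. Here is the idea. If $\fF_R$ is not a fan, then one of its cones is preserved by an isometry of infinite order. By the argument behind Koecher's principle (\cite{Koe54}), holomorphic functions then stay bounded in certain directions at infinity. On the other hand, a general point $x$ of a general K3 surface lies on finitely many curves of geometric genus one in $|L|$, and these degenerate only when $x$ reaches a rational curve in $|L|$. So their $j$-invariants and their normalized tangent vectors at $x$ are multivalued holomorphic objects on the complement of $R$. The divisor of a stable pair contains no log canonical centre. Hence these objects would remain bounded along the log canonical centres of a degenerate surface, and we show that this leads to a contradiction. Section 2 treats the isometries, and Sections 3, 4 and 5 treat the curves.

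\begin{remark}\label{earlier}

(1) Some hypothesis on $R$ is necessary. For $d = 1$ the ramification divisor of the double plane is recognizable, but its semifan is not a fan, by Alexeev, Engel and Thompson (\cite{AET23}).

(2) Besides \cite{AE23}, the closest earlier result is due to Alexeev, Brunyate and Engel (\cite{ABE22}). They consider the $18$-dimensional moduli space of elliptic K3 surfaces with a section, with a divisor supported on the section and the singular fibres. They prove toroidality by computing the fan from integral-affine spheres. Our proof does not use a description of the limit pairs.
\end{remark}

\begin{remark}
By Theorem \ref{main} and the local structure of toroidal compactifications, $\oF$ is analytically locally a finite quotient of a toric variety. In particular it has rational singularities. Moreover, the limit pair of a degeneration determines its limit in a toroidal compactification up to finitely many choices.
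\end{remark}

Our method does not compute the cones, so the following remains open:

\begin{question}
What are the walls of the fan of $R^{\rm rc}$? Is every hyperplane that comes from a decomposition of $L$ into two effective classes a union of cones?
\end{question}

\section{A criterion for toroidality}

The goal of this section is Theorem \ref{criterion}, to which Theorem \ref{main} (2) will be reduced. We first recall what we need from \cite{AMRT}, \cite{Lo03} and \cite[Sect. 5]{AE23}.

Write $F = \Gamma \backslash \D$, where $\D$ is the period domain of a lattice of signature $(2,19)$. The Baily--Borel boundary consists of finitely many points ($0$-cusps) and open modular curves ($1$-cusps). A point of a semitoroidal compactification is \emph{of Type III} if it lies over a $0$-cusp.

Let $I$ be a rational isotropic line and $\Gamma_I \subset \Gamma$ its stabilizer. The unipotent radical $N$ of $\Gamma_I$ is a lattice of signature $(1,18)$. Let $G \subset {\rm O}(N)$ be the image of $\Gamma_I$. It preserves the positive cone $C$, and the union $C^+$ of $C$ and the rational rays on its boundary. A \emph{semifan} $\fF$ assigns to each $I$, compatibly, a $G$-invariant decomposition of $C^+$ into convex cones, which is finite and rational polyhedral on every rational polyhedral subcone of $C^+$. It is a \emph{fan} if all its cones are rational polyhedral. A cone is \emph{maximal} if it has dimension $19$. The compactifications $\oF^{\fF}$ are normal and have the following properties.

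\smallskip
(T1) Every semifan $\fF$ is refined by a fan $\Sigma$, and there is a morphism $\oF^{\Sigma} \to \oF^{\fF}$ over the Baily--Borel compactification. A fan has finitely many $G$-orbits of cones. It can be refined so that a given rational ray of $C$ is one of its cones and $\oF^{\Sigma}$ is projective. The part of $\oF^{\Sigma}$ over a $1$-cusp is irreducible of codimension one.

(T2) Let $\T_{\Sigma}$ be the torus embedding of $\T = N \otimes \C^*$, with orbits $O_{\tau}$ ($\tau \in \Sigma$). Let $\D_{\Sigma}$ be the interior of the closure of $N \backslash \D$ in $\T_{\Sigma}$. There is a $\Gamma_I$-invariant open holomorphic map $q : \D_{\Sigma} \to \oF^{\Sigma}$ with discrete fibres. Here $\Gamma_I$ acts on $\T$ by elements of $G$ composed with translations. If $\tau$ meets $C$, then $O_{\tau} \subset \D_{\Sigma}$ and $q(O_{\tau})$ consists of points of Type III. If $\tau$ is an isotropic ray, then $q(O_{\tau} \cap \D_{\Sigma})$ lies over a $1$-cusp.

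(T3) For each maximal cone $\sigma$ of $\fF$ there is a point $P_{\sigma} \in \oF^{\fF}$ of Type III such that $O_{\tau}$ maps to $P_{\sigma}$ whenever $\tau \in \Sigma$ meets the interior of $\sigma$.

\smallskip
Let $U$ be an open subset of $\oF^{\fF}$ and $\Delta$ a polydisc, possibly a point. We call a meromorphic function on $U \times \Delta$ \emph{admissible} if it is holomorphic on $(U \cap F) \times \Delta$.

\begin{theorem}\label{criterion}
Let $\oF = \oF^{\fF}$ be a projective semitoroidal compactification of $F$ such that:

(1) every irreducible component of $\oF \setminus F$ is a divisor; and

(2) for each point $P \in \oF$ of Type III there are a neighbourhood $U$, a polydisc $\Delta$ and admissible functions $\varphi_1, \ldots, \varphi_l$ on $U \times \Delta$ with the following property. For every projective toroidal compactification $\oF' \to \oF$ and every point $y \in \oF'$ of Type III lying over $U$, the pullback of some $\varphi_i$ fails to be holomorphic along $\{y\} \times \Delta$.

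Then $\fF$ is a fan.
\end{theorem}

\begin{proof}
Assume that $\fF$ is not a fan. Then, for some $I$, a maximal cone $\sigma$ of $\fF$ is not rational polyhedral. Put $P = P_{\sigma}$. Choose a fan $\Sigma$ refining $\fF$, and let $\Sigma(\sigma)$ be the set of its maximal cones contained in $\sigma$.

Every point $v \in C^+$ in the closure of $\sigma$ lies in a cone of $\Sigma(\sigma)$. Indeed, the segments from $v$ to a small ball in the interior of $\sigma$ lie in that interior, except possibly for $v$, and they are covered by finitely many cones of $\Sigma$.

\begin{claim}\label{infinite}
There is $g \in G$ of infinite order with $g\sigma = \sigma$.
\end{claim}

\begin{proof}
The set $\Sigma(\sigma)$ is infinite, since $\sigma$ is convex and not rational polyhedral. By (T1), infinitely many of its members lie in one $G$-orbit. If $\tau$ and $g\tau$ both belong to $\Sigma(\sigma)$, then the interiors of $\sigma$ and $g\sigma$ meet, so $g\sigma = \sigma$. Thus the stabilizer of $\sigma$ is infinite. As ${\rm GL}(N)$ has a torsion-free subgroup of finite index, the claim follows.
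\end{proof}

As $N$ is hyperbolic, after replacing $g$ by a power we are in one of two cases.

(a) $g$ is unipotent. There is a primitive isotropic vector $e \in N$ such that $g^n\lambda/n^2$ tends to a positive multiple of $e$, for each $\lambda \in C$.

(b) $g$ has an eigenvalue $\alpha > 1$. There are linearly independent real isotropic vectors $e_{\pm}$ such that $g^{\pm n}\lambda/\alpha^n$ tends to a positive multiple of $e_{\pm}$, for each $\lambda \in C$.

We call $e$, respectively $e_+$ and $e_-$, the \emph{limit vectors}. They lie in the closure of $\sigma$.

Let $U$ be a neighbourhood of $P$ and $\varphi$ an admissible function on $U \times \Delta$. For $\tau \in \Sigma(\sigma)$, the orbit $O_{\tau}$ is a point mapping to $P$. On the part of $\T$ near this point, the pullback of $\varphi$ has a Laurent expansion
$$\sum_{m \in N^{\vee}} c_m \chi^m\,\, , \qquad c_m \in \sO(\Delta)\,\, .$$
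Put $M(\varphi) := \{m \mid c_m \ne 0\}$. If $\lambda \in \tau \cap N$ is primitive, the order of $\varphi$ along the toric divisor defined by $\lambda$ is the infimum of $m(\lambda)$ over $m \in M(\varphi)$. It is not $-\infty$, because $\varphi$ is meromorphic.

\begin{claim}\label{koecher}
The set $M(\varphi)$ is independent of $\tau \in \Sigma(\sigma)$. Every $m \in M(\varphi)$ is non-negative on the limit vectors.
\end{claim}

\begin{proof}
Suppose that $\tau, \tau' \in \Sigma(\sigma)$ share a wall. The closure of the orbit of this wall is a projective line through $O_{\tau}$ and $O_{\tau'}$, and it maps to $P$ by (T3). It has a connected neighbourhood which is stable under the compact torus and maps into $U$. The intersection of this neighbourhood with $\T$ is a connected Reinhardt domain, on which $\varphi$ has a single Laurent expansion. So the expans at $O_{\tau}$ and $O_{\tau'}$ agree. As $\sigma$ is convex, a general segment joins any two cones of $\Sigma(\sigma)$ through finitely many such walls. This proves the first assertion.

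A lift of $g$ to $\Gamma_I$ preserves the pullback of $\varphi$ and sends $O_{\tau}$ to $O_{g\tau}$. So $M(\varphi)$ is $g$-invariant. Fix $\lambda \in \tau \cap N \cap C$. For $m \in M(\varphi)$, the numbers $m(g^n\lambda)$ ($n \in \Z$) are therefore bounded below. Divide by $n^2$ or by $\alpha^{|n|}$, and pass to the limit.
\end{proof}

\begin{claim}\label{casea}
Case (a) does not occur.
\end{claim}

\begin{proof}
The vector $e$ lies in some $\tau \in \Sigma(\sigma)$, and spans an edge of $\tau$ because it is isotropic. Let $Z' \subset \oF^{\Sigma}$ be the corresponding prime divisor, which dominates a $1$-cusp. Its image $Z \subset \oF$ contains $P$. A $1$-cusp is Zariski open in the Baily--Borel boundary, so $Z$ is an irreducible component of $\oF \setminus F$ by (T1). By (1), $Z$ is a divisor.

Let $U$ be an affine Zariski neighbourhood of $P$. As $U$ is normal, there is a rational function $\varphi$ whose only pole on $U$ is along $Z$. It is admissible and has a pole along $Z'$. Hence $m(e) < 0$ for some $m \in M(\varphi)$, contrary to Claim \ref{koecher}.
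\end{proof}

\begin{claim}\label{caseb}
Case (b) does not occur.
\end{claim}

\begin{proof}
Take $\varphi_1, \ldots, \varphi_l$ as in (2), and put $M = \bigcup_i M(\varphi_i)$. The vector $v = e_+ + e_-$ lies in $C$ and in some $\tau \in \Sigma(\sigma)$. By Claim \ref{koecher} it belongs to
$$\tau_0 := \{\lambda \in \tau \mid m(\lambda) \ge 0 \text{ for all } m \in M\}\,\, .$$
Let $\lambda_1, \ldots, \lambda_k \in N$ generate $\tau$. The vectors $(m(\lambda_1), \ldots, m(\lambda_k)) \in \Z^k$ ($m \in M$) are bounded below. By Dickson's lemma only finitely many of them are minimal for the coordinatewise order. So $\tau_0$ is rational polyhedral. As it meets the open cone $C$, it contains a primitive vector $\lambda \in N \cap C$.

Refine $\Sigma$ to a fan $\Sigma'$ containing the ray of $\lambda$, with $\oF^{\Sigma'}$ projective. Take a point of the orbit of this ray whose image in $\T_{\Sigma}$ is close to $O_{\tau}$. Near this point all $\varphi_i$ are holomorphic, because $\lambda \in \tau_0$. Its image $y \in \oF^{\Sigma'}$ is of Type III and lies over $U$. Since $q$ is open and $\oF^{\Sigma'}$ is normal, all $\varphi_i$ are holomorphic along $\{y\} \times \Delta$. This contradicts (2).
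\end{proof}

Both cases are excluded, so $\fF$ is a fan.
\end{proof}

\section{Some properties of the curves of genus one}

For the rest of the paper, $R$ and $\oF$ are as in Theorem \ref{main}. The moduli stack of stable K3 pairs is a proper Deligne--Mumford stack (\cite{AET23}, \cite{ABE22}), so it has a finite cover by a scheme (\cite[Prop. 2.6]{Vi89}). We may therefore fix a normal projective variety $S$, a finite surjective morphism $\rho : S \to \oF$, and a flat family of the corresponding pairs
$$\pi : (\sX, \epsilon\sR) \to S\,\, .$$
We write $(X_s, \epsilon R_s)$ for the fibres and put $S^{\circ} = \rho^{-1}(F)$. We use the same letter for a divisor and its support. The variety $\sX$ is normal, since the fibres are reduced and Gorenstein and the general one is smooth. The fibre $X_s$ is an ADE K3 surface if and only if $s \in S^{\circ}$.

The geometric generic fibre of $\pi$ has Picard group $\Z L$. It carries a one-dimensional family of integral curves of geometric genus one in $|L|$ (Bogomolov and Mumford; see \cite{MM83}, \cite[Chap. 13]{Hu16}). We spread out the normalizations of these curves. After a generically finite base change, we obtain a smooth variety $B$, a smooth morphism $B \to S$ of relative dimension one, a family of elliptic curves $E \to B$ in Weierstrass form
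\begin{equation}\label{weier}
w_2^2 = w_1^3 + aw_1 + b\,\, , \qquad a, b \in \sO(B)\,\, , \qquad 4a^3 + 27b^2 = 1\,\, ,
\end{equation}
and a generically finite $S$-morphism $f : E \to \sX$ which maps each fibre birationally onto a member of $|L|$. The discriminant has been normalized by extracting a twelfth root, so that $j = 6912a^3$. Put $\theta = dw_1/w_2$, and let $\partial$ be the dual vector field along the fibres of $E \to B$.

Shrinking $B$, we assume that $f$ is \'etale at some point of each fibre of $E \to B$, and that $\pi$ is smooth over the image $S^{\rm gen}$ of $B$. For $h \in \C(E)$, let $\Phi_h$ be the characteristic polynomial of $h$ in the finite extension $\C(E)/\C(\sX)$.

The hypothesis on the support of $R$ is used only in the next theorem:

\begin{theorem}\label{integral}
Let $x$ be a scheme point of $\sX \setminus \sR$. Assume that no divisor of $S$ contained in $S \setminus S^{\circ}$ passes through $\pi(x)$. Then $\Phi_a$, and $\Phi_{\partial f^*u}$ for every $u \in \sO_{\sX,x}$, have their coefficients in $\sO_{\sX,x}$.
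\end{theorem}

\begin{proof}
Let $D \subset \sX$ be a prime divisor through $x$, and let $V \subset \C(E)$ be a valuation ring dominating $\sO_{\sX,D}$. As $\sX$ is normal, it suffices to show that $a \in V$ and $\partial f^*u \in V$ for all such $D$ and $V$.

Put $K = \C(E)$. The elliptic curve $E_K = E \times_B {\rm Spec}\, K$ has a tautological point $o$, and $f$ induces a morphism $f_K : E_K \to \sX_K$. The point $f_K(o)$ extends to a section of $\sX_V$. Its specialization $\bar{x}$, on the geometric special fibre, lies over the generic point of $D$. Let $\bar{A}$ be the specialization of the curve $f_K(E_K)$.

We claim that no rational curve in $\bar{A}$ contains $\bar{x}$. Suppose first that $D$ dominates $S$. Then the geometric special fibre has Picard group $\Z L$, so $\bar{A} \in |L|$ is integral. If it were rational, it would lie in $\sR$, and so would $D$. But $x \notin \sR$. Suppose next that $D$ does not dominate $S$. Then it dominates a divisor of $S$ which meets $S^{\circ}$. So $\bar{x}$ lies over the generic point of an ADE K3 surface, and such a surface is not uniruled. This proves the claim.

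If $a \notin V$, then $j \notin V$. Take a regular projective model of $E_K$ over $V$ to which $f_K$ extends. All geometric components of its special fibre are rational. So $\bar{A}$ is a union of rational curves, contrary to the claim. Hence $a, b \in V$, and \eqref{weier} defines a smooth model $E_V$.

Let $\bar{o} \in E_V$ be the specialization of $o$. Resolve $E_V \dashrightarrow \sX_V$ by point blow-ups. If this map were undefined at $\bar{o}$, the fibre over $\bar{o}$ would map onto a connected union of rational curves in $\bar{A}$ containing $\bar{x}$. So the map is defined at $\bar{o}$. Then $f_K^*u$ and $\partial f_K^*u$ are regular at $\bar{o}$. The value of the latter at $o$ is $\partial f^*u$, which therefore lies in $V$.
\end{proof}

We next follow the curves of genus one into a degenerate fibre.

\begin{definition}\label{cover}
Let $\Omega \ne 0$ be a rational $n$-form on a variety $Z$ of dimension $n$. It is \emph{logarithmic} if $\ord_{\nu}\Omega \ge -1$ for every divisorial valuation $\nu$ of $\C(Z)$. If equality holds, $\nu$ is a \emph{pole} of $\Omega$. We then have a residue $\Res_{\nu}\Omega$ on the divisor $Z_{\nu}$ defining $\nu$.

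An \emph{elliptic cover} of $(Z, \Omega)$ is a family $E' \to B'$ of the form \eqref{weier}, with $\dim B' = n-1$, together with a dominant rational map $f' : E' \dashrightarrow Z$ such that $f'^*\Omega = \theta \wedge \eta$ for a rational $(n-1)$-form $\eta$ on $B'$. We keep the letters $a$, $b$, $\theta$, $\partial$ for every such family.
\end{definition}

If $\nu'$ extends $\nu$ to $\C(E')$ with ramification index $r$, then
\begin{equation}\label{hurwitz}
1 + \ord_{\nu'} f'^*\Omega = r(1 + \ord_{\nu}\Omega)\,\, .
\end{equation}
At a pole, the residue of $f'^*\Omega$ is $r$ times the pullback of the residue of $\Omega$.

\begin{proposition}\label{residue}
Let $\Omega$ be logarithmic, with $n \ge 2$, and let $E' \to B'$ be an elliptic cover of $(Z, \Omega)$. Let $\nu$ be a pole of $\Omega$ such that $a$ is integral over its valuation ring. Let $\nu'$ extend $\nu$ to $\C(E')$. Then, after a birational change of $B'$, there is a prime divisor $B'' \subset B'$ such that $\nu'$ is the order along $E'' := E' \times_{B'} B''$. Moreover, $E'' \dashrightarrow Z_{\nu}$ is an elliptic cover of $(Z_{\nu}, \Res_{\nu}\Omega)$.
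\end{proposition}

\begin{proof}
By \eqref{hurwitz}, $\theta \wedge \eta$ is logarithmic and $\nu'$ is one of its poles. This form has no pole at a point of the generic fibre of $E' \to B'$. So the restriction of $\nu'$ to $\C(B')$ is non-trivial, hence divisorial. Choose a smooth model $B'$ on which its centre is a smooth prime divisor $B''$. We have $\nu'(a) \ge 0$, and thus $\nu'(b) \ge 0$. Shrink $B'$ around the generic point of $B''$ so that $a$ and $b$ are regular and $\eta$ has no zero or pole outside $B''$.

Now $E' \to B'$ is smooth and proper, so $\nu'$ has a centre on $E'$. The divisor of $\theta \wedge \eta$ is $kE''$ with $k \ge -1$. As $E'$ and $E''$ are smooth, $\theta \wedge \eta$ is regular along every exceptional divisor over $E'$. Therefore $\nu' = \ord_{E''}$ and $k = -1$. The residue is $\pm\theta \wedge \Res_{B''}\eta$.
\end{proof}

Restriction to $E''$ commutes with $\partial$. So a monic equation for $a$ or for $\partial f'^*u$ restricts to a monic equation on the new cover, provided that $u$ and the coefficients are regular at $\nu$.

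\begin{proposition}\label{limit}
Let $T$ be a smooth projective curve and $T \to S$ a morphism whose image meets $S^{\rm gen}$. Let $0 \in T$ map to $s$, and put $\sY = \sX \times_S T$. Assume that the coefficients of $\Phi_a$ pull back to functions on $\sY$ which are regular at each point of $X_s \setminus R_s$. Let $Y$ be an irreducible component of $X_s$, and let $\omega_Y$ be the rational $2$-form on $Y$ given by a generator of $\omega_{X_s}$. Then:

(1) The family $E$ specializes to an elliptic cover $f_Y : E_Y \dashrightarrow Y$ of $(Y, \omega_Y)$.

(2) The form $\omega_Y$ is logarithmic, and no pole of $\omega_Y$ has its centre in $R_s$. Proposition \ref{residue} applies to $f_Y$ at every pole of $\omega_Y$.
\end{proposition}

\begin{proof}
We have $\omega_{\sY/T} = \pi^*A$ for a line bundle $A$ on $T$. Choose a reduced divisor $Q \ni 0$ on $T$ of large degree, and a section of $A \otimes \omega_T(Q)$ not vanishing at $0$. This gives $\Omega \in H^0(\sY, \omega_{\sY}(\pi^*Q))$. The pair $(\sY, \pi^*Q)$ is log canonical by inversion of adjunction (\cite[Thm. 4.9]{Ko13}). So $\Omega$ is logarithmic. It has a pole along $Y$, whose residue is a non-zero constant multiple of $\omega_Y$.

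Let $B'$ be an irreducible component of $B \times_S T$, and put $E' = E \times_B B'$. The morphism $E' \to \sY$ is dominant by the choice of $B$. The pullback of $\Omega$ is regular along a general fibre of $E' \to B'$, so it has the form $\theta \wedge \eta$. Thus $E'$ is an elliptic cover of $(\sY, \Omega)$. On $E'$, the function $a$ is a root of the pullback of $\Phi_a$, whose coefficients are regular at the generic point of $Y$. Proposition \ref{residue} gives (1).

The first sentence of (2) holds because $(X_s, \epsilon R_s)$ is semi-log canonical. On $E_Y$, the function $a$ satisfies a monic equation with coefficients regular on $Y \setminus R_s$. So it is integral at every pole of $\omega_Y$.
\end{proof}

\section{Proof of Theorem \ref{main} (1)}

We argue by contradiction, in three steps. If the assertion fails, there is a point $s \in S \setminus S^{\circ}$ near which $S \setminus S^{\circ}$ has codimension at least two. Theorem \ref{integral} then applies at every point of $X_s \setminus R_s$.

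Choose a curve $T \to S$ through $s$ which meets $S^{\rm gen}$. Proposition \ref{limit} gives an elliptic cover $f_Y$ of each component $Y$ of $X_s$. The equations of Theorem \ref{integral} restrict to these covers:

\smallskip
$(*)$ For a scheme point $x \in Y \setminus R_s$ and $u \in \sO_{\sX,x}$, the function $\partial f_Y^*(u|_Y)$ is a root of the restriction of $\Phi_{\partial f^*u}$ to $Y$. In particular it is integral over $\sO_{Y,x}$.

\begin{claim}\label{nonnormal}
$X_s$ is not normal.
\end{claim}

\begin{proof}
Suppose that $Y = X_s$ is normal. It is Gorenstein and is not an ADE K3 surface. So $\omega_Y$ has a pole whose centre is a closed point $x$, and $x \notin R_s$. Apply Proposition \ref{residue} to this pole. We may then assume that $E_Y$ is a smooth family over a smooth curve $B_Y$, and that $f_Y$ maps the generic point of the fibre over some $\beta \in B_Y$ to $x$.

Resolve the indeterminacy of $f_Y$ by point blow-ups. A general fibre is not contracted, so the total fibre over $\beta$ is not contracted either. This fibre is connected. Hence it contains an exceptional curve $H$ whose image in $Y$ is a curve through $x$. Choose $u \in \sO_{\sX,x}$ which is not constant on that curve, and put $\varphi = f_Y^*(u|_Y)$. Then $\varphi$ is regular at the generic point of $H$, and so is $\partial\varphi$ by $(*)$.

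Let $t$ be a coordinate on $B_Y$ at $\beta$. Near the point of $E_Y$ to which $H$ is blown down, choose a holomorphic function $z$ with $\theta \wedge dt = dz \wedge dt$. Then
$$d\varphi \wedge \frac{dt}{t} = (\partial\varphi)\, dz \wedge \frac{dt}{t}\,\, .$$
Taking residues along $H$, we get $d(\varphi|_H) = (\partial\varphi)|_H\, d(z|_H) = 0$, since $z$ is constant on $H$. This contradicts the choice of $u$.
\end{proof}

So $X_s$ is singular along an irreducible curve $D$. It has normal crossings at a general point of $D$, and $D \not\subset R_s$. Fix $u \in \sO_{\sX,D}$ with $u|_D$ non-constant.

\begin{claim}\label{field}
There is a derivation $\xi$ of $\C(\sX)$ over $\C(S)$ which is regular at a general point of $D$ and satisfies $\xi(u)|_D \ne 0$.
\end{claim}

\begin{proof}
Let $Y \supset D$ be a component of $X_s$. The form $\omega_Y$ has a pole along a curve on the normalization of $Y$ which dominates $D$. Apply Proposition \ref{residue} to this pole. We obtain an elliptic curve $E''$ and a non-constant map $f'' : E'' \to D$. By $(*)$, the non-zero function $\partial f''^*(u|_D)$ is a root of the restriction of $\Phi_{\partial f^*u}$ to $D$.

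By Newton's identities, some power sum of the roots of this restricted polynomial is non-zero. In other words, $\Tr\big((\partial f^*u)^k\big)|_D \ne 0$ for some $k \ge 1$, where $\Tr$ is the trace of $\C(E)/\C(\sX)$. Define
$$\xi(v) := \Tr\big((\partial f^*u)^{k-1}\, \partial f^*v\big)\,\, , \qquad v \in \C(\sX)\,\, .$$
This is a derivation over $\C(S)$, because the trace is $\C(\sX)$-linear. Let $x \in D \setminus R_s$ be a point at which $u$ is regular. By Theorem \ref{integral} and the normality of $\sX$, $\xi$ preserves $\sO_{\sX,x}$.
\end{proof}

\begin{claim}\label{divisor}
Near $s$, the set $S \setminus S^{\circ}$ contains the zero set of a holomorphic function vanishing at $s$.
\end{claim}

\begin{proof}
Let $x \in D$ be a general closed point. Subtracting a constant, we assume that $u|_D$ is a coordinate centred at $x$. By flatness and the Morse lemma with parameters, $\sX$ is given near $x$ by an equation
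$$vw = h\,\, , \qquad h = h(u, s')\,\, ,$$
in $\C^3 \times S$, with coordinates $(u, v, w)$ on $\C^3$ and $s' \in S$. Here $h(u, s) = 0$ for all $u$. Applying $\xi$, we find
$$v\,\xi(w) + w\,\xi(v) = h_u\, \xi(u)$$
on $\sX$, where $h_u$ is the derivative in $u$. Reduce modulo $(v, w)$. As $\xi(u)$ is a unit at $x$, we obtain $h_u = h_1h$ for a holomorphic function $h_1(u, s')$. Hence
$$h(u, s') = h(0, s') \exp \int_0^u h_1(u', s')\, du'\,\, .$$
Whenever $h(0, s') = 0$, the fibre $X_{s'}$ is locally given by $vw = 0$. It is then not normal, so $s' \notin S^{\circ}$.
\end{proof}

Claim \ref{divisor} contradicts the choice of $s$. This proves Theorem \ref{main} (1).

\section{Degenerations of Type III and proof of Theorem \ref{main} (2)}

It remains to check condition (2) of Theorem \ref{criterion}. We obtain the required functions from the coefficients $c_1, \ldots, c_n$ of $\Phi_a$. By Theorem \ref{integral}, these are regular on $\pi^{-1}(S^{\circ}) \setminus \sR$.

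We use the following standard facts (\cite{Ku77}, \cite{PP81}; see \cite[Thm. 2.11]{La16} and \cite[Sect. 3]{AE23}). After a finite base change, a one-parameter smoothing of a stable K3 pair is the image of a Kulikov model under a crepant bimeromorphic morphism. If the periods tend to a $0$-cusp, the Kulikov model is of Type III. Each component of its central fibre is then a rational surface on which the double curves form an anticanonical cycle of rational curves.

\begin{theorem}\label{three}
Let $T$ be a smooth projective curve and $T \to S$ a morphism whose image meets $S^{\rm gen}$. Assume that $0 \in T$ maps to a point $s$ with $\rho(s)$ of Type III. Then the pullback of some $c_k$ to $\sY = \sX \times_S T$ has a pole along a component of the fibre over $0$.
\end{theorem}

\begin{proof}
Suppose not. As $\sY$ is normal, all $c_k$ are then regular on $\sY$ at each point of $X_s \setminus R_s$. So Proposition \ref{limit} applies. Let $Y$ be a component of $X_s$. By the facts above, $\omega_Y$ has a pole $\nu$ whose divisor $Y_{\nu}$ is a rational curve. The non-zero $1$-form $\Res_{\nu}\omega_Y$ therefore has a pole. By Proposition \ref{residue}, there is a non-constant map from an elliptic curve to $Y_{\nu}$ under which this form pulls back to a constant multiple of $\theta$. This is impossible, since $\theta$ is regular.
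\end{proof}

\begin{claim}\label{second}
$\oF$ satisfies condition (2) of Theorem \ref{criterion}.
\end{claim}

\begin{proof}
Let $P \in \oF$ be of Type III, and write $\rho^{-1}(P) = \{s_1, \ldots, s_r\}$. For a small connected neighbourhood $U$ of $P$, the set $\rho^{-1}(U)$ is a disjoint union of connected neighbourhoods $W_i$ of the $s_i$. Each $W_i \to U$ is finite and surjective.

On each component $Y$ of each $X_{s_i}$, choose a point outside $\sR$ at which $\pi$ is smooth. Let $\Delta$ be a bidisc. Shrinking $U$, we find open embeddings
$$\iota_{i,Y} : W_i \times \Delta \to \sX \setminus \sR$$
over $W_i$ whose images contain the chosen points.

We may shrink $U$ further so that, for every $s \in W_i$, each component of $X_s$ meets the image of some $\iota_{i,Y}$. Indeed, the components of the fibres have bounded degree. So any sequence of components of fibres over points tending to $s_i$ has a subsequence converging to a non-zero effective $2$-cycle on $X_{s_i}$. Such a cycle contains one of the chosen points.

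Each $\iota_{i,Y}^*c_k$ is meromorphic on $W_i \times \Delta$ and holomorphic on $(W_i \cap S^{\circ}) \times \Delta$. Form its characteristic polynomial for the finite map $W_i \times \Delta \to U \times \Delta$. Let $\varphi_1, \ldots, \varphi_l$ be the coefficients of all these polynomials. They are admissible, since $U$ is normal.

Let $\oF' \to \oF$ be a projective toroidal compactification and $y \in \oF'$ a point of Type III over $U$. Suppose that all $\varphi_1, \ldots, \varphi_l$ are holomorphic along $\{y\} \times \Delta$. Choose an irreducible curve in $\oF'$ through $y$ whose general point lies in $F$ and outside $\rho(S \setminus S^{\rm gen})$. A finite cover $T$ of its normalization maps to $S$. Let $0 \in T$ lie over $y$. Its image $s$ lies in some $W_i$, and $\rho(s)$ is of Type III.

On $T \times \Delta$, near $\{0\} \times \Delta$, the pullback of each $\iota_{i,Y}^*c_k$ satisfies a monic equation with holomorphic coefficients. So it is locally bounded. By the choice of $U$, no $c_k$ has a pole on $\sX \times_S T$ along a component of the fibre over $0$. This contradicts Theorem \ref{three}.
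\end{proof}

By Theorem \ref{main} (1) and Claim \ref{second}, both conditions of Theorem \ref{criterion} hold. Hence $\fF_R$ is a fan, which is Theorem \ref{main} (2).

\end{document}
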